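\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Res}{Res}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vs}{v_\star}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Elastic collisions and the Manakov system]{One elastic collision of solitary waves characterizes the Manakov system}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider two coupled cubic Schr\"odinger equations on the line and their multi-speed solitary waves, which behave at large positive time as two scalar solitary waves, one in each component. We prove that the collision of the two waves is elastic if and only if the system is the integrable Manakov system. The strength of the coupling, the sizes of the waves and their relative speed are arbitrary. In every other case, the range of speeds at which mass travels at large negative time exceeds the original one by an explicit amount. The proof combines an expansion of the solution in exponentials, a residue computation, and a unique continuation argument.
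\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the system
\begin{equation}\label{eq:nls}
\left\{\begin{aligned}
i\partial_t u_1+a_1\partial_x^2 u_1+\mu_1|u_1|^2u_1+\beta|u_2|^2u_1&=0,\\
i\partial_t u_2+a_2\partial_x^2 u_2+\mu_2|u_2|^2u_2+\beta|u_1|^2u_2&=0,
\end{aligned}\right.
\end{equation}
where $u_j:\R\times\R\to\C$, $a_j>0$, $\mu_j>0$ and $\beta\in\R\setminus\{0\}$. It describes two optical pulses with different polarizations or carrier frequencies, as well as mixtures of two Bose--Einstein condensates. Its $H^1$ solutions are global and bounded in $H^1$ (see \cite{Ca03}).

When
\begin{equation}\label{eq:manakov}
a_1=a_2\quad\text{and}\quad\mu_1=\mu_2=\beta,
\end{equation}
\eqref{eq:nls} is the completely integrable system of Manakov \cite{Ma74}, whose solitary waves emerge intact from collisions. By an analysis of resonances between small waves, Zakharov and Schulman \cite{ZaSc82} singled out \eqref{eq:manakov} as the only integrable case in our range of coefficients. Their analysis does not decide the outcome of any given collision.

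For $\omega_j>0$ and $v_j,x_j,\gamma_j\in\R$, set
\begin{gather}
k_j:=\sqrt{\omega_j/a_j},\qquad Q_j(y):=\sqrt{2\omega_j/\mu_j}\,\sech(k_jy),\notag\\
R_j(t,x):=e^{i\left(\omega_jt-\frac{v_j^2t}{4a_j}+\frac{v_jx}{2a_j}+\gamma_j\right)}Q_j(x-v_jt-x_j).\label{eq:soliton}
\end{gather}
Both $(R_1,0)$ and $(0,R_2)$ solve \eqref{eq:nls}. For $v_1\neq v_2$, a \emph{multi-speed solitary wave} is a solution $u=(u_1,u_2)$ such that, for some $c>0$,
\begin{equation}\label{eq:multi}
\norm{u(t)-(R_1(t),R_2(t))}_{H^1}=O(e^{-ct})\quad\text{as }t\to+\infty.
\end{equation}
For $a_1=a_2$, these solutions were constructed by Ianni and Le~Coz \cite{IaLe14} at high relative speed, and by Delebecque, Le~Coz and Weish\"aupl \cite{DeLeWe16} at any relative speed. The latter authors ask what happens when the two waves collide, and they expect the interaction not to be elastic away from \eqref{eq:manakov}. Their simulations show radiation, mass extraction and reflection. Those of Yang and Tan \cite{YaTa00} even show a fractal dependence of the outcome on the speed.

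The rigorous study of inelastic collisions began with the works of Martel and Merle on the quartic Korteweg--de Vries equation, for solitons of very different or nearly equal sizes \cite{MaMe11a,MaMe11b}; see also Mu\~noz \cite{Mu10}. In \cite{MaMe15}, Martel and Merle treated an explicit range of speeds by exhibiting a spatial tail that a pure multi-soliton cannot have. The same equation is the subject of the recent preprint \cite{quartic}. For non-integrable scalar Schr\"odinger equations, collisions have been described in asymptotic regimes: high speed \cite{AbFrSi09}, one small soliton \cite{Pe11}, and low speed \cite{Mo24}.

Our goal is to settle the question of elasticity for \eqref{eq:nls} for all values of the parameters. Since no description of $u$ as $t\to-\infty$ is available in this generality, we use two quantities which always make sense, the extreme speeds of the mass:
\begin{align*}
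w_+&:=\sup\Big\{w\in\R:\ \liminf_{t\to-\infty}\int_{x/t>w}|u(t,x)|^2dx>0\Big\},\\
w_-&:=\inf\Big\{w\in\R:\ \liminf_{t\to-\infty}\int_{x/t<w}|u(t,x)|^2dx>0\Big\}.
\end{align*}
They may be infinite.

\begin{thm}\label{thm}
Let $a_j,\mu_j,\omega_j>0$, $x_j,\gamma_j\in\R$, $\beta\neq0$ and $\vs:=v_1-v_2>0$. Define
\[
\delta:=\min\left\{\vs,\ 2a_1\Im\sqrt{k_1^2+\frac{2ik_2\vs}{a_1}},\ 2a_2\Im\sqrt{k_2^2+\frac{2ik_1\vs}{a_2}}\right\}>0.
\]
There is a unique solution $u$ of \eqref{eq:nls} satisfying \eqref{eq:multi}, and the following alternative holds.
\begin{itemize}
\item[(i)] If \eqref{eq:manakov} holds, then as $t\to-\infty$ the solution converges in $H^1$ to the same two solitary waves, with shifted positions and phases. In particular $w_-=v_2$ and $w_+=v_1$.
\item[(ii)] If \eqref{eq:manakov} fails, then $w_-\leq v_2$, $w_+\geq v_1$, and
\[
w_-\leq v_2-\delta\quad\text{or}\quad w_+\geq v_1+\delta.
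\]
\end{itemize}
\end{thm}

Part (i) is classical; the new statement is (ii). It excludes both an elastic transmission and an elastic rebound, in the following strong sense.

\begin{cor}\label{cor}
Assume that \eqref{eq:manakov} fails and let $u$ be a multi-speed solitary wave. For any solitary waves $R_1^-,R_2^-$ of the form \eqref{eq:soliton}, with arbitrary parameters, and any real functions $\theta_j(t)$ and $\xi_j(t)=o(|t|)$,
\[
\liminf_{t\to-\infty}\sum_{j=1,2}\norm[\big]{u_j(t)-e^{i\theta_j(t)}R_j^-(t,\cdot-\xi_j(t))}_{L^2}>0.
\]
\end{cor}

Thus a single elastic collision forces complete integrability. Observe that $\delta$ does not depend on $\mu_1,\mu_2,\beta$, so it does not become small near the Manakov system.

The proof starts from the idea of \cite{MaMe15} that inelasticity can be read in the tails. For large positive time, the tail of each solitary wave is scattered by the other one. This produces exponential solutions of the free equation, which we call free waves. We first expand $u$ in exponentials (Proposition~\ref{prop:expansion}). We then show that a new free wave is emitted unless \eqref{eq:manakov} holds (Proposition~\ref{prop:emission}). At first order the emission vanishes for infinitely many couplings, for instance for $a_1=a_2$ and $\beta=3\mu_1=3\mu_2$. For those couplings we compute the second order amplitude as a residue, and we use hyperbolic geometry to prove that it vanishes at no speed. This scheme is reminiscent of the higher variational equations of finite-dimensional mechanics \cite{MoRaSi07}. Finally, we prove that a free wave in an outer tail, however small, forces a positive amount of mass to travel at least as fast as that wave when $t\to-\infty$ (Proposition~\ref{prop:detection}).

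We use neither a small parameter nor any assumption on $u$ at negative times. On the other hand, we keep the exponential rate \eqref{eq:multi} of \cite{IaLe14,DeLeWe16} in the definition of $u$. We do not estimate the amount of fast mass, and we do not decide whether it disperses.

Section~\ref{sec:scalar} collects facts on the linearization around one solitary wave. In Section~\ref{sec:main} we state the three propositions and deduce Theorem~\ref{thm} and Corollary~\ref{cor}. The propositions are proved in Sections~\ref{sec:expansion}, \ref{sec:emission} and~\ref{sec:detection}.

\subsection*{Notations}
We write $L^p$, $H^1$ for spaces of scalar or $\C^2$-valued functions, $\mathbf e_1,\mathbf e_2$ for the standard basis of $\C^2$, and $\N=\{0,1,\dots\}$. Square roots have positive real part. Positive constants $c,C$ may depend on all the parameters of Theorem~\ref{thm}, and $X\lesssim Y$ means $X\leq CY$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,+\infty)$.

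\section{Scalar solitary waves}\label{sec:scalar}

Using translations in time and space and phase shifts, we assume $x_j=\gamma_j=0$. Set $y_j:=x-v_jt$, so that $y_2-y_1=\vs t$, and write $u_j=(R_j/|R_j|)U_j$. Then \eqref{eq:nls} becomes $\cP(U)=0$, where
\[
\cP_j(U):=i(\partial_t+v_j\partial_x)U_j+a_j\partial_x^2U_j-\omega_jU_j+\big(\mu_j|U_j|^2+\beta|U_{3-j}|^2\big)U_j.
\]
Condition \eqref{eq:multi} says that $U-Q$ decays exponentially in $H^1$, with $Q:=(Q_1(y_1),Q_2(y_2))$. The \emph{mirror symmetry} consists in changing $x$ into $-x$ and exchanging the two components. It changes $(v_1,v_2,y_1,y_2,w_+,w_-)$ into $(-v_2,-v_1,-y_2,-y_1,-w_-,-w_+)$, so every statement below has a mirror version.

Let $L_0$, $L_1$, $L_2$ be the linearizations of $\cP$ at $0$, $Q_1(y_1)\mathbf e_1$, $Q_2(y_2)\mathbf e_2$. They are $\R$-linear and act separately on the two components. Solutions of $L_jz=0$ satisfy
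\begin{equation}\label{eq:growth}
\norm{z(t)}_{H^1}\lesssim(1+|t-s|)\norm{z(s)}_{H^1}.
\end{equation}
For the component carrying the solitary wave this is Weinstein's estimate \cite{We85}. For the other one it follows from conservation of mass and energy in the moving frame.

For $p,q\in\C$, the operator $L_0$ multiplies $e^{py_1-qy_2}\mathbf e_j$ by $\sigma_j(p,q)$, where
\begin{equation}\label{eq:symbol}
\sigma_1=a_1\big((p-q)^2-k_1^2\big)-i\vs q,\qquad
\sigma_2=a_2\big((p-q)^2-k_2^2\big)-i\vs p.
\end{equation}
We call $e^{py_1-qy_2}\mathbf e_j$ a \emph{free wave} if $\sigma_j(p,q)=0$.

Let $\Re q>0$, and consider a solution of $L_1B=0$ of the form
\begin{equation}\label{eq:mode}
B=(B_1,B_2)=e^{-q\vs t}\varphi(y_1)+e^{-\bar q\vs t}\tilde\varphi(y_1).
\end{equation}
Put $y:=k_1y_1$ and $\tau:=\tanh y$. The coefficient of $e^{-q\vs t}$ in $B_2$ is $e^{i\vs y_1/(2a_2)}f(y)$, where
\begin{equation}\label{eq:PT}
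f''+g\sech^2y\,f=b^2f,\qquad g:=\frac{2\beta a_1}{\mu_1a_2},\qquad k_1b:=\sqrt{k_2^2-\frac{\vs^2}{4a_2^2}+\frac{i\vs q}{a_2}}.
\end{equation}
Note that $b\notin\R$. Write $g=n(n+1)$, with $n$ real or $\Re n=-\frac12$. The solutions of \eqref{eq:PT} which are bounded at $+\infty$ are the multiples of $e^{-by}\,{}_2F_1(-n,n+1;1+b;\frac{1-\tau}2)$. By the connection formula of Gauss, this function equals, near $-\infty$,
\begin{equation}\label{eq:connection}
\frac{\Gamma(1+b)\Gamma(b)}{\Gamma(1+b+n)\Gamma(b-n)}\,e^{-by}(1+\cdots)+\frac{\sin\pi n}{\sin\pi b}\,e^{by}(1+\cdots),
\end{equation}
where the dots are power series in $e^{2y}$. The first coefficient is never zero.

The coefficient of $e^{-q\vs t}$ in $(B_1,\bar B_1)$ is annihilated by
\[
\mathcal H_\nu:=\begin{pmatrix}\partial_y^2-\nu^2+4\sech^2y&2\sech^2y\\2\sech^2y&\partial_y^2+\nu^2-2+4\sech^2y\end{pmatrix},\qquad\nu:=-\sqrt{1+\frac{i\vs q}{\omega_1}}.
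\]
A direct computation (see also \cite{Ka90}) shows that
\begin{equation}\label{eq:kaup}
\Phi_\nu:=e^{\nu y}\big((\nu-\tau)^2,\,-\sech^2y\big)
\end{equation}
solves $\mathcal H_\nu\Phi_\nu=0$. Put $\nu':=-\sqrt{2-\nu^2}$. A basis of solutions consists of $\Phi_{\pm\nu}$ and of $\Phi_{\pm\nu'}$ with its two entries exchanged.

\begin{lem}[Transmission]\label{lem:transmission}
Let $B\neq0$ be a solution of $L_1B=0$ of the form \eqref{eq:mode}, with $\Re q>0$, bounded as $y_1\to+\infty$. After possibly replacing $q$ by $\bar q$, there is a free wave $e^{py_1-qy_2}\mathbf e_j$ with $\Re p<\Re q$ which appears with a nonzero coefficient in the expansions of $B$ both at $y_1=+\infty$ and at $y_1=-\infty$. Moreover, \eqref{eq:PT} and $\mathcal H_\nu\Phi=0$ have no nonzero solution of polynomial growth.
\end{lem}

\begin{proof}
For the second component, use the term $e^{-by}$ in \eqref{eq:connection}. For the first one, a solution of $\mathcal H_\nu\Phi=0$ which does not grow exponentially at $+\infty$ is a combination of $\Phi_\nu$ and of the exchanged $\Phi_{\nu'}$. Their leading terms at $\pm\infty$ are $(\nu\mp1)^2e^{\nu y}$ and $(\nu'\mp1)^2e^{\nu'y}$. These are nonzero, and they cannot be cancelled because $\Im\nu<0<\Im\nu'$. The first is a free wave in $B_1$ with exponent $q$, and the second is the conjugate of a free wave in $B_1$ with exponent $\bar q$.
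\end{proof}

\section{Proof of the main result}\label{sec:main}

We first describe the expansions that we use. A \emph{profile} is a smooth function $\varphi:\R\to\C^2$ with the following property at each of $\pm\infty$: for every $K$ there is a finite linear combination $E$ of functions $y^le^{\kappa y}$ ($l\in\N$, $\kappa\in\C$) such that $\varphi-E$ and all its derivatives are $O(e^{-K|y|})$. The numbers $\kappa$ in the resulting asymptotic series are the \emph{exponents} of $\varphi$ at that end.

A \emph{term at the first wave} is a function
\[
t^me^{-q\vs t}\varphi(y_1),\qquad m\in\N,\quad\Re q\geq0,
\]
where the exponents of the profile $\varphi\neq0$ satisfy $\Re\kappa<0$ at $+\infty$ and $\Re\kappa\geq-\Re q$ at $-\infty$. Its \emph{order} is $\Re q$. It is \emph{regular} if $m=0$ and $q\in k_2\N$. An \emph{inner sum} $A_1$ is a finite sum of such terms with distinct pairs $(m,q)$. Replacing the profiles by their series at $-\infty$, and $\vs t$ by $y_2-y_1$, we obtain a formal sum $[A_1]$ of \emph{monomials}
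\[
\pi_{p,q}(y_1,y_2)\,e^{py_1-qy_2},\qquad\Re p\geq0,\quad\Re q\geq0,
\]
where $\pi_{p,q}$ is a $\C^2$-valued polynomial.

Terms at the second wave are defined by mirror symmetry. They have the form $t^me^{-p\vs t}\psi(y_2)$, their order is $\Re p$, and they are regular if $m=0$ and $p\in k_1\N$. For an inner sum $A_2$ at the second wave, $[A_2]$ is obtained by expanding at $y_2=+\infty$. The operator $\cP$ maps inner sums to inner sums and commutes with $[\,\cdot\,]$.

An \emph{approximation of order} $r\geq0$ is a pair $(A_1,A_2)$ of inner sums, one at each wave, such that:
\begin{itemize}
\item the terms of $A_j$ have order at most $r$, and the part of order $0$ is $Q_j(y_j)\mathbf e_j$;
\item the terms of $\cP(A_j)$ have order greater than $r$;
\item $[A_1]$ and $[A_2]$ have the same monomials in the square $\Re p,\Re q\leq r$.
\end{itemize}

\begin{prop}[Expansion]\label{prop:expansion}
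There is a unique solution of \eqref{eq:nls} satisfying \eqref{eq:multi}. Moreover, there are numbers $0=r_0<r_1<\cdots$ and approximations $(A_1^N,A_2^N)$ of order $r_N$ with the following properties. The differences $A_j^{N+1}-A_j^N$, $j=1,2$, contain only terms of order $r_{N+1}$ and are not both zero. For each $N$ there is $\eps>0$ such that, as $t\to+\infty$,
\begin{equation}\label{eq:remainder}
\norm{U-A_1^N}_{H^1(y_1>0)}+\norm{U-A_2^N}_{H^1(y_2<0)}=O\big(e^{-(r_N+\eps)\vs t}\big).
\end{equation}
\end{prop}

\begin{prop}[Emission]\label{prop:emission}
If all terms of all the sums $A_j^N$ are regular, then \eqref{eq:manakov} holds.
\end{prop}

\begin{prop}[Detection]\label{prop:detection}
If $\kappa$ is an exponent at $-\infty$ of the profile of a term of order $r>0$ in $A_2^N$, then
\[
w_+\geq v_2+\frac{r\vs}{\Re\kappa}.
\]
\end{prop}

We also need to identify the first correction.

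\begin{lem}[First Correction]\label{lem:first}
Assume that $r_N\geq k_2$ and that the terms of order at most $k_2$ in $A_1^N$ and $A_2^N$ are regular. Then the part $B$ of order $k_2$ of $A_1^N$ satisfies $L_1B=0$, $B_1=0$ and $B_2\neq0$.
\end{lem}

\begin{proof}
The sum $A_1^N$ has no term of order in $(0,k_2)$, hence $L_1B=0$. The monomial $2Q_2(0)e^{-k_2y_2}\mathbf e_2$ of $[A_2^N]$ belongs to $[A_1^N]$, hence $B_2\neq0$. If $B_1\neq0$, Lemma~\ref{lem:transmission} applied to $(B_1,0)$ gives a monomial of $[A_1^N]$ with $q=k_2$, $\Re p<k_2$ and $\sigma_1(p,k_2)=0$. This monomial belongs to $[A_2^N]$, so $p$ is real. But then $\Im\sigma_1(p,k_2)=-\vs k_2\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
If \eqref{eq:manakov} holds, then by uniqueness $u$ is the explicit two-soliton of \cite{Ma74,RaLaHi97}. With $X=e^{2k_1y_1}$ and $Y=e^{-2k_2y_2}$, it reads
\[
U=\frac{2\big(Q_1(0)\sqrt X(1+d_1Y),\ Q_2(0)\sqrt Y(1+d_2X)\big)}{1+X+Y+|d_1|^2XY},\qquad
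d_j=\frac{k_1+k_2+\frac{i\vs}{2a_1}}{k_j-k_{3-j}+\frac{i\vs}{2a_1}},
\]
and (i) follows.

Assume that \eqref{eq:manakov} fails. By Proposition~\ref{prop:emission}, there is a first $N$ for which a term is not regular. By mirror symmetry we may assume that this term belongs to $A_2^N$. Its order is $r:=r_N$, and all terms of lower order in $A_1^N$ and $A_2^N$ are regular.

Let $e^{-p\vs t}$ be the exponential factor of this term. Among the terms of $A_2^N$ with factor $e^{-p\vs t}$ or $e^{-\bar p\vs t}$, let $t^mB$ be the sum of those with the highest power of $t$. Thus
\begin{equation}\label{eq:irregular}
m\geq1\quad\text{or}\quad p\notin k_1\N.
\end{equation}
The part of order $r$ of $\cP(A_2^N)$ vanishes, and it differs from $L_2(A_2^N-A_2^{N-1})$ by regular terms. Therefore $L_2B=0$. By the mirror version of Lemma~\ref{lem:transmission}, after possibly conjugating $p$, a free wave $e^{py_1-qy_2}\mathbf e_j$ with $\Re q<r$ appears in $B$ at both ends.

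Consider first the end $y_2=+\infty$. It gives a monomial of $[A_2^N]$ with exponents $(p,q)$, whose $j$-th component is nonzero and has degree $m$ in $y_1$. This monomial belongs to $[A_1^N]$. Since $\Re q<r$, it comes from a regular term, so $q\in k_2\N$. If $q=0$, it comes from $Q_1$, which contradicts \eqref{eq:irregular}. Hence $r>q\geq k_2$, and Lemma~\ref{lem:first} shows that $q\geq2k_2$ if $j=1$.

Consider next the end $y_2=-\infty$. Proposition~\ref{prop:detection} with $\kappa=p-q$ gives
\[
w_+\geq v_2+\frac{r\vs}{r-q}=v_1+\frac{q\vs}{\Re\kappa}.
\]
Solving $\sigma_j(p,q)=0$ for $\kappa$, we find
\[
\frac{q\vs}{\Re\kappa}=
\begin{cases}
2a_1\Im\sqrt{k_1^2+i\vs q/a_1}&\text{if }j=1,\\[1mm]
2a_2\Im\sqrt{k_2^2-\vs^2/(4a_2^2)+i\vs q/a_2}&\text{if }j=2.
\end{cases}
\]
Both expressions increase with $q$, and the second one equals $\vs$ at $q=k_2$. Thus $w_+\geq v_1+\delta$.

Finally, by Lemma~\ref{lem:first} and \eqref{eq:PT}, the term of order $k_2$ of $A_1^N$ has the exponent $-k_2$ at $+\infty$. The mirror version of Proposition~\ref{prop:detection} gives $w_-\leq v_1-\vs=v_2$.
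\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that the sum tends to $0$ along a sequence $t_n\to-\infty$, and let $\omega_j^-,v_j^-$ be the parameters of $R_j^-$. Then $w_+\leq\max_jv_j^-$ and $w_-\geq\min_jv_j^-$, so $|v_1^--v_2^-|\geq\vs+\delta$. In particular the two waves separate. Conservation of $\norm{u_j}_{L^2}$ gives $\omega_j^-=\omega_j$.

The momentum $\sum_j\Im\int\bar u_j\partial_xu_j$ and the energy $\int\big(\sum_ja_j|\partial_xu_j|^2-G(u)\big)$ are conserved, where
\[
G(u):=\tfrac12\mu_1|u_1|^4+\tfrac12\mu_2|u_2|^4+\beta|u_1|^2|u_2|^2.
\]
By interpolation the convergence holds in $H^{1/2}$ and $L^4$. After removing translations and phases, it also holds weakly in $H^1$. With $m_j=\norm{Q_j}_{L^2}^2/(2a_j)$ we obtain
\[
\sum_jm_jv_j^-=\sum_jm_jv_j,\qquad\sum_jm_j(v_j^-)^2\leq\sum_jm_jv_j^2.
\]
Hence $|v_1^--v_2^-|\leq\vs$, a contradiction.
\end{proof}

\section{Asymptotic expansion}\label{sec:expansion}

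We deduce Proposition~\ref{prop:expansion} from two lemmas, which are proved at the end of the section. An inner sum is called \emph{tempered} if its profiles grow at most polynomially. At the first wave, this means that its monomials satisfy $\Re p\geq\Re q$.

\begin{lem}[Solvability]\label{lem:solve}
Let $F$ be a tempered inner sum at the first wave whose terms have order $r>0$. There is a sum $B$ of the same kind such that $L_1B=F$.
\end{lem}

\begin{lem}[Subexponential Growth]\label{lem:stability}
For every $\gamma>0$ there are $\ell,T,\eps,C>0$ such that the following holds. If $t\geq T$, and $W,\tilde W\in\mathcal C([t,t+\ell],H^1)$ stay within distance $\eps$ of $Q$ in $H^1$, then
\[
\sup_{[t,t+\ell]}\norm{W-\tilde W}_{H^1}\leq e^{\gamma\ell}\norm{(W-\tilde W)(t+\ell)}_{H^1}+C\sup_{[t,t+\ell]}\norm{\cP(W)-\cP(\tilde W)}_{H^1}.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
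\emph{Step 1: existence and comparison.}
We have $\norm{\cP(Q)}_{H^1}\lesssim e^{-ct}$. Take $\gamma<c$ and, as in \cite{IaLe14}, consider the solutions equal to $Q$ at the times $T+n\ell$. For $T$ large, Lemma~\ref{lem:stability} and a continuity argument show that they are $Q+O(e^{-ct})$ on $[T,T+n\ell]$, uniformly in $n$. The lemma also shows that their values at time $T$ form a Cauchy sequence. The limit satisfies \eqref{eq:multi}.

Now let $U$ be any solution satisfying \eqref{eq:multi}, and let $W-Q$ decay exponentially in $H^1$. Iterating Lemma~\ref{lem:stability} with $\gamma$ smaller than all the rates involved, we get, for $\Gamma>0$,
\begin{equation}\label{eq:compare}
\norm{\cP(W)}_{H^1}=O(e^{-\Gamma t})\quad\Longrightarrow\quad\norm{U-W}_{H^1}=O(e^{-\Gamma t}).
\end{equation}
If $\cP(W)=0$, the same iteration gives $W=U$. This proves uniqueness.

\emph{Step 2: construction of the approximations.}
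The pair $(Q_1\mathbf e_1,Q_2\mathbf e_2)$ is an approximation of order $0$. Let $(A_1,A_2)$ be one of order $r$. Let $r'$ be the smallest number greater than $r$ among the orders of the terms of $\cP(A_1)$ and $\cP(A_2)$, the values of $\Re p$ in $[A_1]$, and the values of $\Re q$ in $[A_2]$.

Let $Z$ be the sum of the monomials of $[A_2]$ with $\Re q=r'$. Then $\chi(y_1)Z$ is an inner sum at the first wave, with terms of order $r'$. The sums $[A_1+\chi Z]$ and $[A_2]$ agree in the rectangle
\begin{equation}\label{eq:rectangle}
\Re p<r',\qquad\Re q\leq r'.
\end{equation}
The numbers $\Re p$ and $\Re q$ are nonnegative and add under products. Hence $[\cP(A_1+\chi Z)]$ and $[\cP(A_2)]$ also agree in \eqref{eq:rectangle}, where the latter vanishes. So the part $F$ of order $r'$ of $\cP(A_1+\chi Z)$ is tempered. Solve $L_1B=-F$ by Lemma~\ref{lem:solve} and set $A_1':=A_1+\chi Z+B$. All terms of $\cP(A_1')$ have order greater than $r'$. Define $A_2'$ symmetrically.

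The sums $[A_1']$ and $[A_2']$ agree in \eqref{eq:rectangle} and in its mirror image. In the square of side $r'$, their difference $\Delta$ therefore contains only monomials with $\Re p=\Re q=r'$. Since no monomial has $\Re p=\Re q=0$, the cubic terms involving $\Delta$ lie outside this square. Hence $L_0\Delta=0$. But $\Im\sigma_j(p,q)=-\vs r'\neq0$ when $\Re p=\Re q=r'$, so $\Delta=0$. Thus $(A_1',A_2')$ is an approximation of order $r'$. It differs from $(A_1,A_2)$ by the choice of $r'$.

\emph{Step 3: the remainder.}
Let $(A_1,A_2)$ be an approximation of order $r$. Let $M$ be the finite sum of the common monomials in the square, and set
\[
W:=A_1+A_2-M.
\]
Choose $s>r$ smaller than every value of $\Re p$ or $\Re q$ exceeding $r$ which occurs in $\cP(A_j)$, $[A_j]$, $[\cP(A_j)]$ or $\cP(M)$. The following bounds hold for $t\geq1$, up to powers of $t$, and may be differentiated. We have
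\[
A_1-M=O\big(e^{sy_1}\max(1,e^{-ry_2})\big)\quad\text{for }y_1\leq0,
\]
and the mirror bound for $A_2-M$. Using them on the two sides of $y_1+y_2=0$, we see that $W-Q$ decays exponentially in $H^1$.

For $y_2\leq0$ we have $W-A_2=O(e^{-s\vs t}e^{(s-r)y_2})$. Hence $W-A_2$ and $\cP(W)$ are $O(e^{-s\vs t})$ in $H^1(y_2<0)$. The region $y_1\geq0$ is symmetric.

For $y_1\leq0\leq y_2$, the product of $A_1-M$ and $A_2-M$ is $O(e^{-s\vs t})$, so
\[
\cP(W)=\cP(A_1)+\cP(A_2)-\cP(M)+O(e^{-s\vs t}).
\]
The sum $\cP(M)$ has no monomial in the square. Its monomials with $\Re p\leq r$ are those of $[\cP(A_1)]$, and its monomials with $\Re q\leq r$ are those of $[\cP(A_2)]$. After these cancellations, all that remains is $O(e^{sy_1-sy_2})=O(e^{-s\vs t})$. Now \eqref{eq:compare} gives \eqref{eq:remainder} for any $\eps<s-r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
We determine the coefficients of $t^me^{-q\vs t}$ in $(B_1,\bar B_1)$ and $B_2$, starting with the highest $m$. They solve the differential equations of Section~\ref{sec:scalar} with a right-hand side. The limiting equations at $\pm\infty$ have no imaginary characteristic root, and half of their roots lie on each side of the imaginary axis. By Lemma~\ref{lem:transmission} there is no bounded homogeneous solution. Hence there is an exponentially decaying Green function, and a unique solution of polynomial growth. This solution decays exponentially at $+\infty$. Uniqueness ensures compatibility with complex conjugation.

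To see that the solution is a profile, move the potential to the right-hand side. Near $\pm\infty$ the potential is a power series in $e^{-2k_1|y_1|}$ without constant term. By variation of constants, an expansion with error $O(e^{-K|y_1|})$ therefore improves to one with error $O(e^{-(K+k_1)|y_1|})$. Derivatives are handled with the equation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stability}]
Put $L:=L_1+L_2-L_0$. The difference $W-\tilde W$ solves a linear equation whose potentials differ from those of $L$ by $O(\eps+e^{-ct})$ in the algebra $H^1$. We claim that for fixed $\ell$, the backward flow of $L$ on $[t,t+\ell]$ has norm at most $C(1+\ell)+o(1)$ as $t\to+\infty$, with $C$ independent of $\ell$. The lemma follows by choosing $\ell$ with $2C(1+\ell)\leq e^{\gamma\ell}$ and using Gronwall's inequality.

Take $t_n\to+\infty$ and data $z_n$ of norm one at time $t_n+\ell$. After extraction,
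\[
z_n=g_1(y_1)+g_2(y_2)+h_n,\qquad\norm{g_j}_{H^1}\leq1,\quad\norm{h_n}_{H^1}\leq3,
\]
where $h_n$ tends weakly to $0$ as a function of $y_1$ and as a function of $y_2$. Evolve the three pieces by $L_1$, $L_2$ and $L_0$ respectively. By \eqref{eq:growth}, their sum $\tilde z_n$ has norm at most $C(1+\ell)$.

Moreover, $L\tilde z_n\to0$ in $L^1([t_n,t_n+\ell],H^1)$. For the first two pieces, this holds because their trajectories are compact in their own frames and the other potential moves away. For the third piece, it holds because the free flow is compact from $H^1$ into $L^2([0,\ell],H^1_{\mathrm{loc}})$, by local smoothing \cite{CoSa88}. Gronwall's inequality then gives the claim.
\end{proof}

\section{Emission of a free wave}\label{sec:emission}

We now prove Proposition~\ref{prop:emission}. Recall that $\tau=\tanh y$. For $b,\nu\in\C$ define
\[
f_0:=e^{-by},\qquad f_n:=(\partial_y-n\tau)f_{n-1},\qquad h:=e^{\nu y}\sech y.
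\]
By the classical Darboux transformation, $f_n$ solves \eqref{eq:PT} with $g=n(n+1)$, and
\begin{equation}\label{eq:darboux}
(\partial_y+n\tau)f_n=(b^2-n^2)f_{n-1}.
\end{equation}
Define $\tilde f_n$ in the same way with $\bar b$ in place of $b$. Then $F_n:=f_n\tilde f_n$ is the meromorphic extension of $|f_n|^2$. We write $\Res$ for the residue at $y=i\pi/2$.

\begin{lem}[Non-vanishing]\label{lem:residue}
Assume that $\eta:=\Im b^2>0$ and $\nu^2=1+2i\alpha\eta$ with $\alpha\geq1$. If $n\geq1$ and $n\alpha>1$, then $\Res(F_nh'')\neq0$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:emission}]
Assume that all terms are regular. Then $r_N\in k_1\N\cup k_2\N$, so $r_N\to+\infty$. Each monomial of $[A_1^N]$ therefore belongs to $[A_2^{N'}]$ for $N'$ large, and has real $p$ and $q$. In other words, the profiles of $A_1^N$ have only real exponents at $-\infty$. By mirror symmetry we may assume that $\alpha:=a_2/a_1\geq1$.

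By Lemma~\ref{lem:first}, the term of order $k_2$ has profile $e^{i\vs y_1/(2a_2)}f(k_1y_1)\mathbf e_2$. Here $f\neq0$ decays at $+\infty$ and solves \eqref{eq:PT} with
\[
k_1b=k_2+\frac{i\vs}{2a_2},\qquad\eta=\Im b^2=\frac{k_2\vs}{a_2k_1^2}>0.
\]
The second term of \eqref{eq:connection} would give the non-real exponent $k_2+i\vs/a_2$. Hence $\sin\pi n=0$. Since $g\neq0$, we can write $g=n(n+1)$ with an integer $n\geq1$, and $f$ is a multiple of $f_n$.

Let $\varphi$ be the first component of the profile of order $2k_2$, viewed as a function of $y=k_1y_1$. The equation at this order reads
\[
\mathcal H_\nu\Psi=C_0F_n\sech y\,(1,1),\qquad\Psi:=(\varphi,\bar\varphi),\qquad\nu^2=1+\frac{2ik_2\vs}{\omega_1}=1+2i\alpha\eta,
\]
with $C_0\in\R\setminus\{0\}$ and $\Re\nu<0$. Consider the bilinear Wronskian $\mathcal W:=\Phi_\nu\cdot\Psi'-\Phi_\nu'\cdot\Psi$. Since $h''=((\nu-\tau)^2-\sech^2y)h$, formula \eqref{eq:kaup} gives
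\[
\mathcal W'=C_0F_nh''.
\]
The right-hand side is $e^{\vartheta y}$ times a rational function of $e^{2y}$, where $\vartheta=\nu+1-2\Re b\notin\R$. In each of the half-planes $\pm\Re y>0$, we expand it in exponentials and integrate term by term. This gives $\mathcal W$ up to a constant. The constant is zero on the right because $\mathcal W\to0$ at $+\infty$. It is zero on the left because $\Psi$ has only real exponents there, so that all exponents of $\mathcal W$ have imaginary part $\Im\nu\neq0$.

Thus $\mathcal W(y+i\pi)=e^{i\pi\vartheta}\mathcal W(y)$ in both half-planes. The integral of $\mathcal W'$ around the rectangle $[-1,1]+i[0,\pi]$ is therefore
\[
(1-e^{i\pi\vartheta})\big(\mathcal W(1)-\mathcal W(-1)\big)+(e^{i\pi\vartheta}-1)\big(\mathcal W(1)-\mathcal W(-1)\big)=0,
\]
the two contributions coming from the horizontal and the vertical sides. The only pole inside is $i\pi/2$, so $\Res(F_nh'')=0$. By Lemma~\ref{lem:residue}, $n=\alpha=1$, that is, $a_1=a_2$ and $\beta=\mu_1$. Since $a_1=a_2$, the mirror argument also applies, and it gives $\beta=\mu_2$.
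\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:residue}]
Set $S_n:=\Res(F_nh)$ and $I_n:=\Res(F_nh'')$, and note that $S_0\neq0$. Write $z_n:=b^2-n^2=\eta(\xi_n+i)$ with $\xi_n\in\R$. By \eqref{eq:darboux}, the products $E_n:=f_n\tilde f_{n-1}$ and $\tilde E_n:=f_{n-1}\tilde f_n$ satisfy
\begin{align*}
E_n'&=F_n+z_nF_{n-1},&\tilde E_n'&=F_n+\bar z_nF_{n-1},\\
F_{n-1}'-2n\tau F_{n-1}&=E_n+\tilde E_n,&F_n'+2n\tau F_n&=\bar z_nE_n+z_n\tilde E_n.
\end{align*}
Multiply the last two identities by $h'$ and take residues. Derivatives have no residue, and $2\tau h'=(\nu^2-1)h-h''$. We obtain
\begin{align*}
S_n&=\eta(in\alpha-\xi_n)S_{n-1}-\tfrac{n-1}2I_{n-1},\\
\tfrac{n+1}2I_n&=\eta(in\alpha+\xi_n)S_n+\eta^2(\xi_n^2+1)S_{n-1}.
\end{align*}
As long as the denominators do not vanish, put
\[
\zeta_n:=in\alpha-\frac{(n-1)I_{n-1}}{2\eta S_{n-1}},\qquad\Theta_n(\zeta):=\frac{\xi_n\zeta+1}{\xi_n-\zeta}.
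\]
The recursion becomes $\zeta_1=i\alpha$, $S_n=\eta(\zeta_n-\xi_n)S_{n-1}$, and
\begin{equation}\label{eq:recursion}
\frac{(n+1)I_n}{2\eta S_n}=in\alpha-\Theta_n(\zeta_n),\qquad
\zeta_{n+1}=\frac{(2n+1)i\alpha+n\Theta_n(\zeta_n)}{n+1}.
\end{equation}
The map $\Theta_n$ is a hyperbolic rotation of the upper half-plane, and its only fixed point there is $i$. It therefore preserves the closed disc $K_n$ with diameter $[i/(n\alpha),in\alpha]$, which is a hyperbolic disc centered at $i$.

We show by induction that $S_{n-1}\neq0$, and that $\zeta_n$ either is interior to $K_n$ or equals $in\alpha$. This holds for $n=1$. If it holds for $n$, then $\Im\zeta_n>0$, so $S_n\neq0$. Since $\Theta_n(\zeta_n)\in K_n$, \eqref{eq:recursion} places $\zeta_{n+1}$ in a disc centered on the imaginary axis, lying above the line $\Im\zeta=1$, and with highest point $i(n+1)\alpha$. Except for this point, that disc is interior to $K_{n+1}$. The induction is complete.

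Now let $n\alpha>1$. If $\zeta_n$ is interior to $K_n$, then so is $\Theta_n(\zeta_n)$. If $\zeta_n=in\alpha$, then $\zeta_n$ is not fixed by $\Theta_n$. In both cases $\Theta_n(\zeta_n)\neq in\alpha$, and $I_n\neq0$ by \eqref{eq:recursion}.
\end{proof}

\section{Detection of free waves}\label{sec:detection}

It remains to prove Proposition~\ref{prop:detection}. We may assume $w_+<+\infty$. By Galilean invariance we also assume $v_2=0$, so that $y_2=x$. The first two lemmas upgrade the absence of fast mass, known only along a sequence of times and without any rate, to exponential decay.

\begin{lem}[Almost Convexity]\label{lem:convexity}
For every $\lambda>w_+$, as $t\to-\infty$,
\[
\int_{x<\lambda t}|u(t,x)|^2dx=O\big(|t|^{-1}\log|t|\big).
\]
\end{lem}

\begin{lem}[Exponential Localization]\label{lem:localization}
Let $w_0>\max(w_+,0)$ and $D:=\{(t,x):x\leq\min(0,w_0t)\}$. Then
\[
\big|U(t,x)-\mathbf 1_{t\geq0}\,Q_2(x)\mathbf e_2\big|\lesssim e^{-c(|t|+|x|)}\quad\text{on }D.
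\]
\end{lem}

Given $0<w_1<w_2$, we say that a function $F(t,x)$ has \emph{rate $k_0$ in} $L^p_tL^2_x$ if
\[
e^{-k(x-wt)}F\in L^p(\R,L^2)\quad\text{for all }k\in(0,k_0)\text{ and }w\in(w_1,w_2).
\]

\begin{lem}[Weighted Estimate]\label{lem:weighted}
Let $z\in\mathcal C(\R,H^1)$ satisfy $|z|\lesssim e^{-c(|t|+|x|)}$. If $L_0z$ has rate $k_0$ in $L^1_tL^2_x$, then $z$ has rate $k_0$ in $L^\infty_tL^2_x$.
\end{lem}

We first explain how these lemmas imply the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:detection}]
Fix $w_\sharp>\max(w_+,0)$. It suffices to prove that the profiles of order $r>0$ in $A_2^N$ are $O(e^{kx})$ at $-\infty$ for every $k<r\vs/w_\sharp$. Indeed, this gives $w_\sharp\geq r\vs/\Re\kappa>0$, and $w_\sharp$ is arbitrary. For a profile, such a bound in local $L^2$ norms implies the pointwise bound, with all derivatives.

We argue by induction over the finitely many orders in $A_2^N$. Let $A$ and $B$ be the sums of the terms of order less than $r$ and equal to $r$, and assume the claim for the terms of $A$ of positive order. Take $w_\sharp<w_0<w_1<w_2$ and set
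\[
z:=\chi\big(x-\min(0,w_0t)\big)(U-A),\qquad k_\sharp:=r\vs/w_2.
\]
By the induction hypothesis, $A$ satisfies the same bound on $D$ as $U$ does in Lemma~\ref{lem:localization}. Hence $|z|\lesssim e^{-c(|t|+|x|)}$. By \eqref{eq:remainder} we also have
\begin{equation}\label{eq:timedecay}
\norm{(U-A)(t)}_{H^1(x<0)}\lesssim e^{-\Gamma t}\quad\text{for }t\geq0\text{ and every }\Gamma<r\vs.
\end{equation}

We claim that $z$ has rate $k_\sharp$ in $L^\infty_tL^2_x$. The function $L_0z$ is a sum of three parts.

The first part contains the derivatives of the cut-off. It is supported in a strip of unit width along $\partial D$, is bounded in $L^2$, and obeys \eqref{eq:timedecay} in $L^2$. Since $w_1>w_0$, it has rate $k_\sharp$ in $L^1_tL^2_x$.

The second part is $-\chi\cP(A)$. Every term of $\cP(A)$ has some order $\tilde r\geq r$, and so comes from products of terms of $A$. Its profile is therefore $O(e^{k'x})$ for some $k'>\tilde r\vs/w_0$. Up to a power of $t$, the weighted term is bounded by $e^{(kw-\tilde r\vs)t+(k'-k)x}$. For $k<k_\sharp$ and $w\in(w_1,w_2)$ this decays exponentially on $D$. So this part also has rate $k_\sharp$.

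The third part is the difference of the cubic terms. It is $O(e^{-c(|t|+|x|)}|z|)$ for $t\leq0$ and $O(e^{-c|x|}|z|)$ for $t\geq0$. Let $k_0\in(0,k_\sharp]$ be the largest rate of $z$ not exceeding $k_\sharp$, and suppose that $k_0<k_\sharp$. Fix a positive $k\in(k_0-c,k_0)$. Since $r\vs>k_0w_2$, interpolation with \eqref{eq:timedecay} gives
\[
\norm{e^{-kx}z(t)}_{L^2}\lesssim e^{-\gamma t}\quad\text{for }t\geq0,\text{ with some }\gamma>k_0w_2.
\]
Hence the third part has a rate greater than $k_0$ for $t\geq0$. The same is true for $t\leq0$, thanks to the factor $e^{-c(|t|+|x|)}$. Lemma~\ref{lem:weighted} then contradicts the choice of $k_0$. This proves the claim.

Let $I=[-d-1,-d]$ with $d\geq1$. By the claim and \eqref{eq:remainder}, there is $\eps>0$ such that, for all $k<k_\sharp$ and $w\in(w_1,w_2)$,
\[
e^{r\vs t}\norm{B(t)}_{L^2(I)}\lesssim e^{(r\vs-kw)t-kd}+e^{-\eps t},\qquad t\geq0.
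\]
Use this for $t\in[Kd,Kd+1]$, with $K=k_\sharp/\eps$ and $(k,w)$ close to $(k_\sharp,w_2)$. The time factors $t^me^{-i\vs t\Im p}$ in $e^{r\vs t}B$ are linearly independent. On this interval they can be separated at the cost of a power of $d$. Therefore each profile of $B$ is $O(e^{-k'd})$ in $L^2(I)$ for every $k'<r\vs/w_2$. Letting $w_2$ decrease to $w_\sharp$ completes the induction.
\end{proof}

In the next proof we optimize the position of a virial cut-off, which forces the cut-off to avoid concentrations of mass. A related idea underlies the convex function of Graf \cite{Gr90} in many-body scattering.

\begin{proof}[Proof of Lemma~\ref{lem:convexity}]
We first check that $\norm{xu(t)}_{L^2}\lesssim1+|t|$. The function $z=u_j-R_j$ solves a Schr\"odinger equation with the real potential $V=\mu_j|u_j|^2+\beta|u_{3-j}|^2$ and the source $(\mu_j|R_j|^2-V)R_j$. By \eqref{eq:multi}, the time derivative of $\norm{\min(|x|,n)z}_{L^2}$ is $O(e^{-ct})$, uniformly in $n$. Integrating from $+\infty$ gives $xu(0)\in L^2$, and the $H^1$ bound gives the linear growth.

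In this proof we replace $u(t,x)$ by $\bar u(-t,-x)$ and let $t\to+\infty$. Set
\[
\rho:=\sum_j\frac{|u_j|^2}{2a_j},\qquad J:=\sum_j\Im(\bar u_j\partial_xu_j).
\]
The local conservation laws are
\[
\partial_t\rho+\partial_xJ=0,\qquad\partial_tJ+\partial_x\Big(\sum_j\big(2a_j|\partial_xu_j|^2-\tfrac{a_j}2\partial_x^2|u_j|^2\big)-G(u)\Big)=0.
\]
Fix $w_+<\lambda_1<\lambda_2<\lambda$. Choose $K$ such that $(\lambda_1-w)_+\int\rho\leq K(w-\lambda_2)^2$ for all $w\in\R$. Put $\phi_\ell(y):=\ell\log(1+e^{y/\ell})$ for $\ell>0$, $\phi_0(y):=y_+$, and
\[
f_\ell(t,w):=\int\phi_\ell(x-wt)\rho\,dx-Kt(w-\lambda_2)^2,\qquad\Lambda_\ell(t):=\max_{w\in\R}f_\ell(t,w).
\]
Then $0\leq\Lambda_0(t)/t\leq\int(x/t-\lambda_1)_+\rho$. By the Cauchy--Schwarz inequality and the definition of $w_+$, the quotient $\Lambda_0(t)/t$ is bounded for $t\geq1$ and has lower limit zero.

We claim that on every interval $[T,4T]$, $T\geq1$, the function $\Lambda_0$ differs from a convex function by at most a fixed constant. Take $\ell=\sqrt T$ and $t\in[T,4T]$. Let $w$ maximize $f_\ell(t,\cdot)$, and put $y=x-wt$. Comparison with $w\pm s/t$ gives
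\[
\int\big(\phi_\ell(y+s)+\phi_\ell(y-s)-2\phi_\ell(y)\big)\rho\,dx\leq\frac{2Ks^2}t.
\]
The bracket is nonnegative, and it is at least $cs$ when $s\geq\ell$ and $|y|\leq s/2$. Hence the mass $m_n$ of the interval $I_n=\{n\ell\leq y\leq(n+1)\ell\}$ satisfies $m_n\lesssim(1+|n|)/\ell$. On $I_n$ we have $0\leq\phi_\ell-\phi_0\lesssim\ell e^{-|n|}$. It follows that $0\leq\Lambda_\ell(t)-\Lambda_0(t)\leq C$.

Next, the conservation laws give
\[
\partial_t^2f_\ell(t,w)=\int\phi_\ell''(y)\Big(\sum_j2a_j\Big|\partial_xu_j-\frac{iw}{2a_j}u_j\Big|^2-G(u)\Big)dx-\sum_j\frac{a_j}2\int\phi_\ell^{(4)}(y)|u_j|^2dx.
\]
On $I_n$, the weight $\phi_\ell''$ is comparable to $e^{-|n|}/\ell$, and $|\phi_\ell^{(4)}|\lesssim\phi_\ell''/\ell^2$. The Gagliardo--Nirenberg inequality, applied to $e^{-iwx/(2a_j)}u_j$, gives
\[
\int_{I_n}|u_j|^4\leq\eps\int_{I_n}\Big|\partial_xu_j-\frac{iw}{2a_j}u_j\Big|^2+C_\eps\Big(m_n^3+\frac{m_n^2}\ell\Big).
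\]
Taking $\eps$ small, we obtain at the maximizer
\[
\partial_t^2f_\ell(t,w)\geq-C\sum_{n\in\mathbb Z}\frac{e^{-|n|}}\ell\Big(m_n^3+\frac{m_n^2}\ell+\frac{m_n}{\ell^2}\Big)\geq-\frac C{T^2}.
\]
The function $f_\ell(\cdot,w)$ touches the continuous function $\Lambda_\ell$ from below at $t$. Since $t$ is arbitrary, $\Lambda_\ell(t)+Ct^2/T^2$ is convex on $[T,4T]$. This proves the claim.

The bounded sequence $d_n:=2^{-n}(\Lambda_0(2^{n+1})-\Lambda_0(2^n))$ therefore satisfies $d_{n+1}\geq d_n-C2^{-n}$. It converges to some $d$, and $d_n\leq d+C2^{-n}$. For $t\in[2^n,2^{n+1}]$ the claim also gives
\[
d_{n-1}(t-2^n)-C\leq\Lambda_0(t)-\Lambda_0(2^n)\leq d_n(t-2^n)+C.
\]
Hence $\Lambda_0(t)/t\to d$, so $d=0$. Summing the bounds on $d_n$ yields $\Lambda_0(t)=O(\log t)$. We conclude with $(\lambda-\lambda_2)t\int_{x>\lambda t}\rho\leq f_0(t,\lambda_2)\leq\Lambda_0(t)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:localization}]
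Fix $\max(w_+,0)<\lambda_0<\lambda_\infty<w_0$. By Lemma~\ref{lem:convexity} and \eqref{eq:multi}, the mass $m(t)$ of $u$ on the time slices of $\Omega:=\{x<\min(-t,\lambda_0t)\}$ is $O((1+|t|)^{-9/10})$. The $H^1$ bound gives $\int|u|^p\lesssim m(t)^{(p+2)/4}$ on these slices for $p\geq2$. So $u\in L^{5/2}(\Omega)\cap L^6(\Omega)$. For $T$ large and $\lambda\in[\lambda_0,\lambda_\infty]$, set
\[
\Omega_T(\lambda):=\{t\leq T,\ x<-T-\lambda(2T-t)\}\subset\Omega,\qquad\mathcal N(\lambda):=\norm{u}_{L^6(\Omega_T(\lambda))}.
\]
We will show that, if $\lambda+\eta\leq\lambda_\infty$, $\eta>0$ and $\eta^2T$ is large enough, then
\begin{equation}\label{eq:iteration}
\mathcal N(\lambda+\eta)\leq C\mathcal N(\lambda)^{11/7}+CT^Ce^{-c\eta^2T}.
\end{equation}

\emph{Step 1: a kernel estimate.}
Fix a component $j$, and put $a=a_j$ and $S(t)=e^{iat\partial_x^2}$. We split frequencies with a cut-off of Ehrenpreis type (see \cite[Chapter 1]{Ho83}). For an integer $n\geq3$, define $\xi_0$ and $h$ by $2a\xi_0=\lambda+\eta/3$ and $2anh=\eta/3$. Let
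\[
\theta(\xi):=\frac1{n!\,h^n}\sum_{l=0}^n(-1)^l\binom nl(\xi-\xi_0-lh)_+^n.
\]
This is $\mathbf 1_{\xi>\xi_0}$ convolved $n$ times with $h^{-1}\mathbf 1_{[0,h]}$. The corresponding Fourier multiplier $\Pi$ is an average of half-line projections, so it is uniformly bounded on $L^p$ for each $1<p<\infty$.

Let $t>0$ and $Y:=(\lambda+\eta/3)t-x>0$. In the oscillatory integral of $e^{i(x\xi-at\xi^2)}$ against the $l$-th summand, rotate the contour to $\xi=\xi_0+lh-is$, $s>0$. There the exponential has modulus at most $e^{-Ys}$. The convolution kernel of $S(t)\Pi$ at $x$ is thus bounded by
\begin{equation}\label{eq:kernel}
\frac1Y\Big(\frac2{hY}\Big)^n=\frac1Y\Big(\frac{12an}{\eta Y}\Big)^n.
\end{equation}
By symmetry, \eqref{eq:kernel} also bounds the kernel of $S(t)(1-\Pi)$ when $t<0$ and $Y:=(\lambda+2\eta/3)t-x>0$.

\emph{Step 2: proof of \eqref{eq:iteration}.}
For $t\leq T$ let $z:=\chi(x+T+\lambda(2T-t))u_j$. Then $\norm{z(T)}_{L^2}\lesssim e^{-cT}$, and $z(t)\to0$ in $L^2$ as $t\to-\infty$. Write Duhamel's formula from $-\infty$ for $\Pi z$ and from $T$ for $(1-\Pi)z$. By Strichartz estimates, the contribution of the data and of the cubic term to the $L^6$ norm is at most a constant times
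\[
e^{-cT}+\norm[\big]{|u|^3}_{L^{6/5}(\Omega_T(\lambda))}\leq e^{-cT}+\mathcal N(\lambda)^{11/7}\norm{u}_{L^{5/2}(\Omega)}^{10/7}.
\]

The remaining source is bounded in $L^\infty_tL^1_x$. It is supported in a strip of unit width along the oblique side of $\Omega_T(\lambda)$. Let $(t',x')$ lie in this strip, and let $x=-T-(\lambda+\eta)(2T-t)-d$ with $t\leq T$ and $d\geq0$. The kernel is evaluated at $(t-t',x-x')$. In both cases $t'<t$ and $t<t'\leq T$, the corresponding $Y$ satisfies
\[
Y\geq\frac\eta3\big(2T-\min(t,t')\big)+d-1\geq\frac\eta4\big(2T-\min(t,t')\big)+d\geq\frac{\eta T}4.
\]
With $n=\lfloor\eta^2T/(48ea)\rfloor$, the bound \eqref{eq:kernel} is at most $e^{-n}(\eta T)^3Y^{-4}$. Integrating in $t'$ and taking the $L^6$ norm in $(t,d)$ gives $O(T^Ce^{-n})$. Since $z=u_j$ on $\Omega_T(\lambda+\eta)$, this proves \eqref{eq:iteration}.

\emph{Step 3: iteration.}
Fix a small $\eps_0>0$. For $T$ large, $\mathcal N(\lambda_0)\leq\eps_0$. Define $\lambda_{l+1}=\lambda_l+\eta_l$, where $\eta_l^2T=C_1((3/2)^l+\log T)$ and $C_1$ is large. Then \eqref{eq:iteration} gives by induction $\mathcal N(\lambda_l)\leq\eps_0^{(3/2)^l}$, as long as $\lambda_l\leq\lambda_\infty$. The sum of the $\eta_l$ over the indices with $(3/2)^l\leq c_1T$ is
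\[
O\big(\sqrt{c_1}+T^{-1/2}(\log T)^{3/2}\big).
\]
This is less than $\lambda_\infty-\lambda_0$ for $c_1$ small and $T$ large. Therefore $\norm{u}_{L^6(\Omega_T(\lambda_\infty))}\leq e^{-cT}$ for all large $T$.

Let $(t,x)\in D$ be far from the origin, with $t\leq c_2|x|$ and $c_2$ small. A unit neighborhood of this point lies in $\Omega_T(\lambda_\infty)$ for some $T$ comparable to $|t|+|x|$. The function $u$ is uniformly H\"older continuous, because $u$ is bounded in $H^1$ and $\partial_tu$ in $H^{-1}$. This gives the pointwise bound at $(t,x)$. For $t\geq c_2|x|$, the bound follows directly from \eqref{eq:multi}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weighted}]
We work with the $j$-th components of $z$ and $F:=L_0z$, and take Fourier transforms in $x$ at $\zeta=\xi-ik$. Put $\varpi:=a_j\zeta^2+v_j\zeta+\omega_j$, so that $|e^{-i\varpi t}|=e^{-k(2a_j\xi+v_j)t}$. For small $k>0$ we have $i\partial_t\hat z=\varpi\hat z+\hat F$. The exponential decay of $z$ then yields
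\begin{align*}
\hat z(t,\zeta)&=-i\int_{-\infty}^te^{-i\varpi(t-s)}\hat F(s,\zeta)\,ds&&\text{if }2a_j\xi+v_j>w_1,\\
\hat z(t,\zeta)&=i\int_t^{+\infty}e^{-i\varpi(t-s)}\hat F(s,\zeta)\,ds&&\text{if }2a_j\xi+v_j<w_2.
\end{align*}
By the assumption on $F$, the right-hand sides are holomorphic in the corresponding halves of the strip $0<k<k_0$. They agree on the overlap for small $k$, hence on the whole overlap. So they extend $\hat z(t,\cdot)$ holomorphically to the strip.

Given $w\in(w_1,w_2)$, use the first formula where $2a_j\xi+v_j\geq w$ and the second one elsewhere. We get
\[
e^{kwt}\norm{\hat z(t,\cdot-ik)}_{L^2}\lesssim\int_\R\norm{e^{-k(x-ws)}F(s)}_{L^2}\,ds.
\]
The right-hand side is locally bounded for $k\in(0,k_0)$. The Paley--Wiener theorem for a strip gives the same bound for $\norm{e^{-k(x-wt)}z(t)}_{L^2}$.
\end{proof}

\end{document}
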